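# Units and Picard groups of the Drinfeld tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finite extension of $\mathbf Q_p$. We compute, up to a subgroup of finite exponent, the Picard groups of all the coverings of the Drinfeld half-plane over the finite extensions of $F$. For $F=\mathbf Q_p$ and $p\ge5$ these groups realize the $p$-adic local Langlands correspondence, with Bloch–Kato groups as multiplicity spaces. We also show that, in any dimension, every unit of the Drinfeld tower comes from the first covering.

## Introduction

Drinfeld's symmetric space has trivial Picard group, and its units are described by measures (van der Put [FvdP] in dimension one, Junger [Ju1] in general). Little is known about the same groups for its coverings. Junger [Ju2] computed the units of the first covering, and Taylor [Ta] proved that its Picard group has non-zero $p$-torsion. To our knowledge the units have not been determined beyond the first level, and the Picard group has not been computed at any positive level.

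In this article we determine the units in all dimensions and at all levels. In dimension one we compute the Picard group at all levels, up to bounded torsion. The answer for $\mathrm{GL}_2(\mathbf Q_p)$ is an arithmetic counterpart of the description of the $p$-adic étale cohomology of the tower by Colmez, Dospinescu and Nizioł [CDN1].

### 0.1. The main results

Let $X_n$ be the covering of level $n$ of the symmetric space $\Omega$ of dimension $d$. It carries commuting actions of $G=\mathrm{GL}_{d+1}(F)$ and of the group $\check G$ of units of a division algebra. The notation is recalled in § 0.2.

**Theorem 0.1.** *Suppose that $d=1$, $F=\mathbf Q_p$ and $p\ge 5$. Let $K$ and $L$ be finite extensions of $\mathbf Q_p$, with $L$ large enough. If $\Pi$ is an absolutely irreducible admissible unitary $L$-Banach representation of $G$, then*
$$\mathrm{Hom}_G\big(\Pi^*,\,L\otimes_{\mathbf Q_p}\mathrm{Pic}(X_{n,K})_{\mathbf Q}\big)\simeq H^1_f(K,V_{M,\mathcal L})\otimes_L \mathrm{JL}(M)$$
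*if $\Pi=\Pi_{M,\mathcal L}$ with $M$ supercuspidal of level $\le n$. This space is zero otherwise.*

The topological $\mathbf Q_p$-vector space structure on $\mathrm{Pic}(X_{n,K})_{\mathbf Q}$ is supplied by the next theorem, which holds for all $F$. If $E$ is a Fréchet space with an action of $G$, let $E^b$ be the space of vectors with bounded orbit. Put
$$\mathcal H_n=\mathrm{coker}\big(\Omega^1(X_n)^b\to H^1_{\rm dR}(X_n)^b\big).$$

**Theorem 0.2.** *Suppose that $d=1$ and $n\ge1$, and let $K$ be a finite extension of $F$.*

(i) *There is a $G\times\check G$-equivariant isomorphism $\mathrm{Pic}(X_{n,K})_{\mathbf Q}\simeq K\otimes_F\mathcal H_n$.*

(ii) *An absolutely irreducible representation of $\mathrm{Gal}(X_n/\Omega)$ occurs in $\overline F\otimes_F\mathcal H_n$ if and only if it has dimension $>1$.*

(iii) *If $K$ is large* (§ 1.2)*, then $\mathrm{Pic}(X_{n,K})$ is profinite. Its torsion subgroup has finite exponent, and the quotient by this subgroup is isomorphic to $\mathbf Z_p^{\mathbf N}$.*

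The $p$-torsion distinguishes $\mathbf Q_p$ from the other fields. This is deduced from the corresponding results of [CDN2] on étale cohomology.

**Theorem 0.3.** *Suppose that $d=1$, $n\geq 1$ and that $K$ is sufficiently large.*

(i) *If $F=\mathbf Q_p$ and $p>2$, the Pontryagin dual of $\mathrm{Pic}(X_{n,K})[p^\infty]$ is a smooth representation of $G$ of finite length.*

(ii) *If $F\ne\mathbf Q_p$, the dual of $\mathrm{Pic}(X_{n,K})[p]$ is not admissible.*

The last result holds in every dimension. Let $(\Sigma_n)_n$ be a compatible system of connected components of the $X_{n,\mathbf C_p}$.

**Theorem 0.4.** *For all $d\ge1$ and $n\ge1$ we have $\mathcal O(\Sigma_n)^*=\mathcal O(\Sigma_1)^*$.*

**Corollary 0.5.** *If $1\le m\le n$, the kernel of $\mathrm{Pic}(\Sigma_m)\to\mathrm{Pic}(\Sigma_n)$ is the group of all characters of $\mathrm{Gal}(\Sigma_n/\Sigma_m)$. In particular $\mathrm{Pic}(\Sigma_m)[p]\ne0$ for every $m\ge 1$.*

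*Remark 0.6.* (i) That the characters of $\mathrm{Gal}(\Sigma_2/\Sigma_1)$ inject into $\mathrm{Pic}(\Sigma_1)$ is the theorem of [Ta].

(ii) For $d\ge2$ we obtain only the subgroups of cor. 0.5, not the whole Picard group. For $d=1$, prop. 2.4 describes the whole group, torsion included, but in terms of a semistable model.

### 0.2. Notation

**0.2.1. The tower.** Let $\varpi$ be a uniformizer of $F$ and let $C=\mathbf C_p$. The space $\Omega$ is the complement of the $F$-rational hyperplanes in $\mathbf P^d_F$. Let $D$ be the central division algebra over $F$ of invariant $1/(d+1)$. We put

- $\check G=D^*$, and $\check G_n=1+\mathfrak m_D^n$ for $n\geq 1$;
- $\check G^1$ for the kernel of the reduced norm, and $\Delta_n=\check G^1/(\check G^1\cap\check G_n)$.

We let $X_n$ be the usual model over $F$ of the quotient of the $n$-th Drinfeld covering [Dr] by the central element $\varpi$ of $G$. It is a smooth Stein space, finite étale over $\Omega$ with group $\check G/\varpi^{\mathbf Z}\check G_n$. Each of its geometric components is Galois over $\Omega_C$ with group $\Delta_n$ ([St], [Fa]).

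**0.2.2. Types.** Suppose that $F=\mathbf Q_p$ and $d=1$. We follow the normalizations of [CDN1], [CDN2]. A *supercuspidal type* $M$ is an $L$-$(\varphi,N,\mathcal G_{\mathbf Q_p})$-module of rank $2$ and slope $1/2$ whose Weil–Deligne representation is irreducible. To it are attached:

- smooth irreducible representations $\mathrm{LL}(M)$ of $G$ and $\mathrm{JL}(M)$ of $\check G$;
- an $L$-vector space $M_{\rm dR}$ of dimension $2$;
- for each line $\mathcal L\subset M_{\rm dR}$, a representation $V_{M,\mathcal L}$ of $\mathcal G_{\mathbf Q_p}$ with Hodge–Tate weights $0,1$ and tangent space $M_{\rm dR}/\mathcal L$, and the corresponding Banach representation $\Pi_{M,\mathcal L}$ of $G$ [Cz].

We say that $M$ has *level* $\le n$ if $\mathrm{JL}(M)$ factors through $\check G/p^{\mathbf Z}\check G_n$. We take $L$ so large that all irreducible representations of this finite group, and the corresponding types, are defined over $L$.

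### 0.3. Outline of the proofs

The $\ell$-adic cohomology of the tower shows that $\check G^1$ preserves the absolute value of any unit. Liouville's theorem then gives th. 0.4 (chapter 1).

In dimension one, the same input shows that the dual graph of a semistable model $\mathfrak X$ is a union of trees. This identifies the Picard group with $H^1(\mathfrak X,\mathcal O)$ up to bounded torsion (chapter 2). The latter group is far from zero, although the generic fibre is Stein. We compute it from the bounded classes in de Rham cohomology (chapter 3).

The multiplicities in a quotient are not determined formally by those in the numerator and denominator. To prove th. 0.1 we show that the multiplicities form vector bundles over Kisin's rings (chapter 4).

## 1. Units

The aim of this chapter is to prove th. 0.4 and cor. 0.5.

### 1.1. Recollections on $\ell$-adic cohomology

Fix a prime $\ell\ne p$. Let $\rho$ be an irreducible $\overline{\mathbf Q}_\ell$-representation of $\check G/\varpi^{\mathbf Z}\check G_n$. Its Jacquet–Langlands transfer is a generalized Steinberg representation $\mathrm{St}_s(\tau)$ with $s\mid d+1$, and $s=d+1$ if and only if $\rho$ is a character. We need the following part of non-abelian Lubin–Tate theory.

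**Theorem 1.1** (Drinfeld and Carayol [Ca] for $d=1$; Boyer [Bo] and Faltings [Fa] in general, see [Da]).

(i) *The $\rho$-isotypic part of $H^i_c(X_{n,C},\overline{\mathbf Q}_\ell)$ is zero for $i>d+s-1$.*

(ii) *If $d=1$, a lift of Frobenius is killed on the $\rho$-isotypic part of $H^1_c$ by a polynomial whose roots have weight $0$ if $\rho$ is a character, and weight $1$ otherwise.*

Since $H^{2d}_c(X_{n,C},\mathbf Z_\ell)$ is free of finite rank, Poincaré duality gives an equivariant injection
$$H^1(X_{n,C},\mathbf Z_\ell)\hookrightarrow \mathrm{Hom}\big(H_c^{2d-1}(X_{n,C},\mathbf Z_\ell),\mathbf Z_\ell(-d)\big).\tag{1.2}$$

### 1.2. The dual graph

Suppose that $d=1$. By [CDN1, prop. A.1] and [CDN2, prop. 2.7], $X_n$ has an equivariant semistable formal model over a finite extension of $F$. The components of its special fibre are proper and form finitely many $G$-orbits.

We call a finite Galois extension $K/F$ *large* if $X:=X_{n,K}$ has a regular semistable model $\mathfrak X$ over $\mathcal O_K$ with the following properties:

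- the group $G\times\check G\times\mathrm{Gal}(K/F)$ acts on $\mathfrak X$;
- the components of the special fibre $Y$ are proper, smooth and geometrically connected, and form finitely many $G$-orbits;
- the nodes of $Y$ are rational.

Every Galois extension containing a certain finite extension of $F$ is large: one extends scalars and takes the minimal resolution of the nodes.

Let $\mathcal T$ be the dual graph of $Y$, let $V$ be its set of vertices, and let $Y_v$ be the component indexed by $v\in V$. The graph is locally finite and has finitely many connected components, all infinite. A *current* is an antisymmetric $\mathbf Z$-valued function on the oriented edges whose sum over the edges leaving any vertex is zero.

**Proposition 1.3.** *The connected components of $\mathcal T$ are trees, and $\check G^1$ acts trivially on currents.*

*Proof.* The Mayer–Vietoris sequence for $Y$ and the spectral sequence of nearby cycles give equivariant injections
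$$H^1(\mathcal T,\mathbf Z_\ell)\hookrightarrow H^1(X_C,\mathbf Z_\ell),\qquad H^1_c(\mathcal T,\mathbf Q_\ell)\hookrightarrow H^1_c(X_C,\mathbf Q_\ell).$$
The group $\mathcal G_K$ acts trivially on the two sources.

By (1.2) and th. 1.1 (ii), only the weights $1$ and $2$ occur in the first target. Hence $H^1(\mathcal T,\mathbf Z_\ell)=0$, and $\mathcal T$ has no cycle.

The part of weight $0$ of the second target is fixed by $\check G^1$. So $\check G^1$ acts trivially on $H^1_c(\mathcal T,\mathbf Q)$, and therefore on $\mathrm{Hom}(H^1_c(\mathcal T,\mathbf Z),\mathbf Z)$, which is the group of currents. ∎

### 1.3. Proof of theorem 0.4

The dimension $d$ is again arbitrary.

**Lemma 1.4.** *If $u\in\mathcal O(\Sigma_n)^*$ and $\delta\in\check G^1$, then $w=\delta(u)/u$ is constant.*

*Proof.* Bounded analytic functions on $\Omega_C$ are constant [Bk]. If $w$ is bounded, its characteristic polynomial over $\mathcal O(\Omega_C)$ thus has constant coefficients, and $w$ is constant. So it suffices to bound $w$.

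• *The case $d=1$.* The function $\log|u|$ factors through the retraction of $\Sigma_n$ onto the corresponding component of $\mathcal T$. It is affine on the edges, and its slopes form a current. By prop. 1.3, $u$ and $\delta(u)$ have the same current. Hence $|w|$ is constant.

• *The case $d\ge2$.* If $\rho$ occurs in $H_c^{2d-1}$, then $s\ge d$ by th. 1.1 (i). As $s\mid d+1$, this forces $s=d+1$. By (1.2), $\check G^1$ therefore acts trivially on $H^1(\Sigma_n,\mathbf Z_\ell(1))$. So the Kummer class of $w$ is zero, which means that $w$ is an $\ell^k$-th power for every $k$.

Let $x,x'\in\Omega(C)$, and let $Z$ be the intersection of $\Omega_C$ with a line through $x$ and $x'$. The Berkovich curve $Z$ is connected, being the complement in $\mathbf P^1$ of a set of points of type 1. Its preimage $Z'$ in $\Sigma_n$ is a smooth curve, each component of which surjects onto $Z$.

The slopes of $\log|w|$ on $Z'$ are integers divisible by every $\ell^k$, so they vanish. Thus $|w|$ is constant on each component of $Z'$. It has the same maximum above $x$ as above $x'$, and so it is bounded. ∎

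By the lemma, $\delta\mapsto\delta(u)/u$ is a continuous character of $\check G^1$ of finite order. The closed commutator subgroup of $\check G^1$ is $\check G^1\cap\check G_1$ (Riehm [Ri]). Hence $u$ is fixed by $\mathrm{Gal}(\Sigma_n/\Sigma_1)$, which proves th. 0.4.

For cor. 0.5, put $P=\mathrm{Gal}(\Sigma_n/\Sigma_m)$. By Galois descent, the kernel in question is $H^1(P,\mathcal O(\Sigma_n)^*)$. The action of $P$ is trivial by th. 0.4, so this group is $\mathrm{Hom}(P,C^*)$. Finally $P$ is a $p$-group, non-trivial for $n$ large. ∎

## 2. The Picard group and the semistable model

From now on $d=1$. In this chapter $K$ is large, with uniformizer $\pi$ and residue field $k$. We compare $\mathrm{Pic}(X)$ with $H^1(\mathfrak X,\mathcal O)$ and prove th. 0.3.

### 2.1. Preliminaries

For a finite set $S\subset V$, let $\mathfrak U_S\subset\mathfrak X$ be the complement of the $Y_v$ with $v\notin S$. Its generic fibre $U_S$ is a quasi-compact separated curve without proper component, hence an affinoid [FM].

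Let $\mathcal F$ be a vector bundle on $\mathfrak X$. A finite Čech complex of $\mathcal F$ on $\mathfrak U_S$ is $p$-adically complete, and it becomes acyclic in positive degrees after inverting $p$. By the open mapping theorem:
$$H^i(\mathfrak U_S,\mathcal F)\ \text{is killed by a power of } p\ \text{for } i\geq 1.\tag{2.1}$$

Let $\omega$ be the sheaf of logarithmic differentials on $\mathfrak X$, and let $\omega^\bullet=[\mathcal O\to\omega]$. Let $\mathrm{Pic}^0$ denote the group of line bundles of degree $0$ on every $Y_v$. An index $j$ denotes reduction modulo $\pi^j$.

**Lemma 2.2.** (i) *If $\mathcal F$ is a vector bundle or $\omega^\bullet$, then $H^i(\mathfrak X,\mathcal F)=\varprojlim_{S,j}H^i(\mathfrak U_{S,j},\mathcal F/\pi^j)$, and this group is profinite.*

(ii) *We have $\mathrm{Pic}(\mathfrak X)=\varprojlim_{S,j}\mathrm{Pic}(\mathfrak U_{S,j})$, and $\mathrm{Pic}^0(\mathfrak X)$ is profinite.*

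(iii) *The module $H^1(\mathfrak X,\mathcal O)$ is torsion-free, with reduction $\prod_vH^1(Y_v,\mathcal O)$ modulo $\pi$. Moreover $H^1(\mathfrak X,\omega)=0$.*

*Proof.* For (i) and (ii) we argue as in [CDN2, § 2.2]. Let $S'$ be the union of $S$ and its neighbours. The inclusion $\mathfrak U_{S,j}\subset\mathfrak U_{S',j}$ factors through the schematic closure $Z$ of $\mathfrak U_{S,j}$, which is a proper curve over the finite ring $\mathcal O_K/\pi^j$.

The coherent cohomology groups of $Z$ are finite, and so are $\mathcal O(Z)^*$ and $\mathrm{Pic}^0(Z)$. So the projective systems in (i) are isomorphic, as pro-objects, to systems of finite groups. They have no $R^1\varprojlim$, which gives (i). The same applies to the system of the $\mathcal O(\mathfrak U_{S,j})^*$, which gives the formula in (ii). The subgroup $\mathrm{Pic}^0(\mathfrak X)$ is closed and has finite image in each $\mathrm{Pic}(\mathfrak U_{S,j})$, so it is profinite.

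For (iii), the functions on $Y$ are locally constant, so they lift to $\mathfrak X$. Thus $H^1(\mathfrak X,\mathcal O)$ is torsion-free. Its reduction is $H^1(Y,\mathcal O)$, since $H^2$ vanishes by (i). This group equals $\prod_vH^1(Y_v,\mathcal O)$ because $\mathcal T$ has no cycle.

If $Z$ is a connected finite union of components of $Y$, then $\omega|_Z$ is the dualizing sheaf of $Z$ twisted by a non-zero effective divisor. So $H^1(Z,\omega|_Z)=0$. Passing to the limit gives $H^1(Y,\omega/\pi)=0$, and Nakayama's lemma for compact modules gives $H^1(\mathfrak X,\omega)=0$. ∎

### 2.2. Line bundles on the model

**Proposition 2.3.** *If $a$ is large enough, the exponential induces a continuous injection $H^1(\mathfrak X,\pi^a\mathcal O)\to\mathrm{Pic}^0(\mathfrak X)$ whose cokernel has finite exponent.*

*Proof.* Choose $a$ such that $\exp:\pi^a\mathcal O\to1+\pi^a\mathcal O$ is an isomorphism of sheaves. By dévissage from $Y$, the units of $\mathfrak X_a$ are locally constant, so they lift to $\mathfrak X$. We get an exact sequence
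$$0\to H^1(\mathfrak X,\pi^a\mathcal O)\to\mathrm{Pic}^0(\mathfrak X)\to\mathrm{Pic}^0(\mathfrak X_a).$$
The kernel of $\mathrm{Pic}^0(\mathfrak X_a)\to\mathrm{Pic}^0(Y)$ is a successive extension of $a-1$ quotients of $H^1(Y,\mathcal O)$, so it is killed by $p^{a-1}$.

As $\mathcal T$ has no cycle, $\mathrm{Pic}^0(Y)$ embeds in $\prod_v\mathrm{Pic}^0(Y_v)$. The factors are finite groups, and they fall into finitely many isomorphism classes. The product therefore has finite exponent. ∎

### 2.3. Passage to the generic fibre

We adapt to the infinite graph $\mathcal T$ the classical description of the Picard group of a curve by means of a regular model [Ra]. For $f\in\mathbf Z^V$ put $h(f)=\mathcal O(\sum_vf(v)Y_v)$. The degree of $h(f)$ on $Y_w$ is
$$(\nabla^2 f)(w)=\sum_{v\sim w}\big(f(v)-f(w)\big).$$
Let $\mathrm{Harm}\subset\mathbf Z^V$ be the kernel of $\nabla^2$.

**Proposition 2.4.** (i) *We have $\mathrm{Pic}(X)=\mathrm{Pic}^0(\mathfrak X)/h(\mathrm{Harm})$.*

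(ii) *The subgroup $h(\mathrm{Harm})$ is closed and is killed by $N=|\Delta_n|$.*

(iii) *The resulting profinite topology on $\mathrm{Pic}(X)$ is the one defined by the restriction maps to the discrete groups $\mathrm{Pic}(U_S)$.*

*Proof.* • *Step 1: proof of* (i). As $X$ is a Stein curve, every line bundle on $X$ comes from a locally finite divisor. The closure of this divisor in the regular formal scheme $\mathfrak X$ is a Cartier divisor. So $\mathrm{Pic}(\mathfrak X)\to\mathrm{Pic}(X)$ is surjective. Its kernel is $h(\mathbf Z^V)$, since a trivialization on $X$ has a vertical divisor.

It remains to see that $\nabla^2:\mathbf Z^V\to\mathbf Z^V$ is surjective. Let $g\in\mathbf Z^V$. For each $v$ choose an infinite ray starting at $v$, in such a way that each edge lies on only finitely many of the rays. This is possible because the complement of a finite set of vertices has only finitely many finite components.

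Send a flow of intensity $g(v)$ along the ray of $v$, and add these flows. The sum has divergence $g$. Since $\mathcal T$ has no cycle, it is the gradient of some $f\in\mathbf Z^V$, and $\nabla^2f=g$.

• *Step 2: $N$ kills $h(\mathrm{Harm})$.* We may work on one connected component $X^0$ of $X$. Let $f\in\mathrm{Harm}$. Its gradient is a current, so $\delta f-f$ is constant for $\delta\in\Delta_n$ by prop. 1.3. As $\Delta_n$ is finite, this constant is zero.

Normalize the valuation by $v(\pi)=1$. Extend $f$ affinely to the edges, and then to the Berkovich curve $X^0_C$ by retraction. We obtain a harmonic function with integer slopes which is invariant under $\Delta_n$. It descends to a harmonic function $\bar f$ on $\Omega_C$. The local degrees of $X^0_C\to\Omega_C$ divide $N$, so $N\bar f$ has integer slopes.

A harmonic function on an open disc is constant. Hence $N\bar f$ is determined, up to a constant, by a current on the Bruhat–Tits tree. By van der Put's theorem [FvdP, § 2.7], every such current comes from a unit $u\in\mathcal O(\Omega_K)^*$. The divisor of $u$ on the model of $X^0$ is then $\sum_v(Nf(v)+c)Y_v$ for some integer $c$. Thus $h(Nf)$ is trivial.

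• *Step 3: $h(\mathrm{Harm})$ is closed.* The group $\mathrm{Harm}$ is the projective limit of its images in the $\mathbf Z^S$. These images are free of finite rank and the transition maps are surjective, so $\mathrm{Harm}$ is topologically a product of copies of $\mathbf Z$. The map $h$ is continuous and factors through the compact group $\mathrm{Harm}/N$. This completes the proof of (ii).

• *Step 4: proof of* (iii). By (2.1), the map $H^1(\mathfrak U_S,\pi^j\mathcal O)\to H^1(\mathfrak U_S,\pi^a\mathcal O)$ is zero for $j$ large. A line bundle which is trivial on $\mathfrak U_{S,j}$ is then trivial on $\mathfrak U_S$. So the restriction maps are continuous. By compactness it suffices to show that they are jointly injective.

Let $\mathcal E\in\mathrm{Pic}^0(\mathfrak X)$ be trivial on every $U_S$. Choose $S$ meeting each component of $\mathcal T$ in a subtree, and such that all components of its complement are infinite. Such sets $S$ are cofinal. On $\mathfrak U_{S'}$ we have $\mathcal E\simeq\mathcal O(\sum_{v\in S'}f(v)Y_v)$, and $\nabla^2f$ vanishes on $S$.

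We extend $f$ to an element of $\mathrm{Harm}$ by continuing it with constant slope along one ray in each component of the complement of $S$, and with slope zero on the other edges. This shows that $\mathcal E$ lies in the closure of $h(\mathrm{Harm})$, and we conclude by (ii). ∎

Combining lemma 2.2 (iii) with props. 2.3 and 2.4, we obtain the following.

**Corollary 2.5.** *The group $\mathrm{Pic}(X)$ is profinite, and its torsion subgroup has finite exponent. The exponential induces a topological isomorphism*
$$H^1(\mathfrak X,\mathcal O)[1/p]\simeq\mathrm{Pic}(X)_{\mathbf Q}$$
*which is equivariant for $G\times\check G\times\mathrm{Gal}(K/F)$.*

### 2.4. Proof of theorem 0.3

Assume that $K$ contains $\mu_p$, and put $H=H^1_{\text{ét}}(X,\mu_p)$. We use three results of [CDN2, th. 2.1, 4.1, 2.13]:

- $H$ is profinite for the topology given by restriction to the $U_S$, and $H^\vee$ is a smooth representation of $G$;
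- if $F=\mathbf Q_p$ and $p>2$, then $H^\vee$ has finite length;
- if $F\neq\mathbf Q_p$ and $K$ is sufficiently large, then $H^\vee$ is not admissible.

The Kummer surjection $H\to\mathrm{Pic}(X)[p]$ is continuous by prop. 2.4 (iii). By cor. 2.5, $\mathrm{Pic}(X)[p^\infty]$ is a finite successive extension of closed $G$-stable subgroups of $\mathrm{Pic}(X)[p]$. This proves (i).

For (ii) it suffices to show that the kernel $\mathcal O(X)^*/p$ of the Kummer surjection has admissible dual. Let $B=X/\check G^1$, a finite disjoint union of copies of $\Omega_K$. By lemma 1.4, $\mathcal O(B)^*$ has finite index in $\mathcal O(X)^*$. So the kernel contains, with finite index, the image of $H^1_{\text{ét}}(B,\mu_p)=\mathcal O(B)^*/p$.

By van der Put's theorem, $\mathcal O(\Omega_K)^*/p$ is an extension of the dual of the Steinberg representation by the finite group $K^*/p$. Its dual is admissible, and (ii) follows. ∎

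## 3. Bounded de Rham cohomology

The aim of this chapter is to compute $H^1(\mathfrak X,\mathcal O)[1/p]$ and to finish the proof of th. 0.2. We keep the notation of chapter 2.

### 3.1. A comparison theorem

**Proposition 3.1.** *The natural map $H^1(\mathfrak X,\omega^\bullet)[1/p]\to H^1_{\rm dR}(X)$ is injective with image $H^1_{\rm dR}(X)^b$. It is continuous on the compact module $H^1(\mathfrak X,\omega^\bullet)$.*

This is a de Rham analogue of [CDN1, prop. 2.12], which identifies étale cohomology with the bounded part of pro-étale cohomology.

*Proof.* We put on $\mathcal O(U_S)$ and $\Omega^1(U_S)$ the norms defined by the lattices $\mathcal O(\mathfrak U_S)$ and $\omega(\mathfrak U_S)$. These norms are compatible with the action of $G$.

• *Step 1: a local estimate.* Let $S$ be a finite subtree, and let $W_S$ be the tube of $\bigcup_{v\in S}Y_v$. Then $U_S\subset W_S\subset U_{S'}$. The space $W_S$ is a connected wide open curve, so $H^1_{\rm dR}(W_S)$ has finite dimension [Co]. Hence $d:\mathcal O(W_S)/K\to\Omega^1(W_S)$ is a closed embedding of Fréchet spaces. There is therefore a constant $c$ such that
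$$\inf_{a\in K}\|f-a\|_{U_S}\le c\,\|df\|_{U_{S'}}\qquad\text{for all }f\in\mathcal O(U_{S'}).\tag{3.2}$$
Subtrees of bounded size form finitely many $G$-orbits, so $c$ can be chosen uniformly for such subtrees.

• *Step 2: a Čech complex.* For $r\ge1$, let $\mathfrak U_v^r$ be the open $\mathfrak U_S$ attached to the ball $S$ of centre $v$ and radius $r$. Orient the edges, and put $\mathfrak U_e^r=\mathfrak U_v^r\cap\mathfrak U_w^r$ for $e=(v,w)$.

The vertices $v$ such that $\mathfrak U_v^r$ contains a given point form a non-empty finite subtree, which is contractible. Hence $R\Gamma(\mathfrak X,\omega^\bullet)$ is the fibre of
$$\prod_vR\Gamma(\mathfrak U^r_v,\omega^\bullet)\to\prod_eR\Gamma(\mathfrak U^r_e,\omega^\bullet).$$
By (2.1) and the finiteness of the number of orbits, a single power of $p$ kills the higher cohomology of $\mathcal O$ and $\omega$ on all these opens. So, for every $r$, the space $H^1(\mathfrak X,\omega^\bullet)[1/p]$ is the quotient of the space of *bounded* families
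$$\eta_v\in\Omega^1(U^r_v),\quad f_e\in\mathcal O(U_e^r),\qquad \eta_w-\eta_v=df_e,$$
by the families $(df_v,\,f_w-f_v)$ with $(f_v)_v$ bounded. The same description without the bounds gives $H^1_{\rm dR}(X)$. These descriptions are compatible with restriction from $r+1$ to $r$.

• *Step 3: injectivity.* Consider a bounded cocycle for $r=2$ which is the coboundary of an arbitrary family $(f_v)$. By (3.2) there are constants $a_v$ such that the $f_v-a_v$ are uniformly bounded on the $U_v^1$. Then the differences $a_w-a_v$ along the edges are uniformly bounded.

By the ultrametric inequality, $(a_v)$ is bounded on each of the finitely many components of $\mathcal T$. So $(f_v)$ is bounded for $r=1$, and the class is zero.

• *Step 4: the image.* The image of $H^1(\mathfrak U_{S'},\omega^\bullet)$ in $H^1_{\rm dR}(W_S)$ is bounded. Indeed, by (2.1), a fixed multiple of it comes from $\omega(\mathfrak U_{S'})$. This gives the continuity. It also shows that the image of the $G$-stable module $H^1(\mathfrak X,\omega^\bullet)$ consists of bounded vectors.

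Conversely, let $\eta\in\Omega^1(X)$ represent a bounded class. Let $W_v$ be the tube attached to the ball of centre $v$ and radius $2$. For $v$ in a finite set of orbit representatives, the classes of the $g^*\eta$, $g\in G$, form a bounded subset of the finite-dimensional space $H^1_{\rm dR}(W_v)$. Choose a linear section of $\Omega^1(W_v)\to H^1_{\rm dR}(W_v)$ and translate by $G$. We obtain, for every $v\in V$, a decomposition
$$\eta|_{W_v}=\eta_v+dh_v$$
with the $\eta_v$ uniformly bounded on the $U_v^2$.

By (3.2) there are constants $a_e$ such that the $h_v-h_w-a_e$ are uniformly bounded on the $U_e^1$. Since $\mathcal T$ has no cycle, we can add constants to the $h_v$ so that all the $a_e$ vanish. Then $(\eta_v,\,h_v-h_w)$ is a bounded cocycle representing the class of $\eta$. ∎

**Corollary 3.3.** *There is an equivariant exact sequence*
$$0\to\Omega^1(X)^b\to H^1_{\rm dR}(X)^b\to\mathrm{Pic}(X)_{\mathbf Q}\to0,$$
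*obtained by inverting $p$ in an exact sequence of compact modules.*

*Proof.* The functions on $\mathfrak X$ are locally constant and $H^1(\mathfrak X,\omega)=0$ (lemma 2.2). The Hodge filtration therefore gives an exact sequence of compact modules
$$0\to H^0(\mathfrak X,\omega)\to H^1(\mathfrak X,\omega^\bullet)\to H^1(\mathfrak X,\mathcal O)\to0.$$
The translates of a suitable $\mathfrak U_S$ cover $\mathfrak X$, so $H^0(\mathfrak X,\omega)[1/p]=\Omega^1(X)^b$. We conclude by prop. 3.1 and cor. 2.5. ∎

### 3.2. Proof of theorem 0.2

(i) For $K$ large this is cor. 3.3, since taking bounded vectors commutes with finite extension of scalars. An arbitrary $K_0$ is contained in a large $K$. Norms of line bundles show that $\mathrm{Pic}(X_{n,K_0})_{\mathbf Q}$ is the space of $\mathrm{Gal}(K/K_0)$-invariants of $\mathrm{Pic}(X_{n,K})_{\mathbf Q}$. The result follows by Galois descent.

(ii) The $\check G^1$-invariants of $K\otimes\mathcal H_n$ form the analogous space for $B=X/\check G^1$. The arguments above apply to $B$ and the minimal resolution of its standard model, whose components are all rational. By lemma 2.2 (iii) these invariants vanish, so no character of $\check G$ occurs.

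Conversely, let $\Gamma\subset G/\varpi^{\mathbf Z}$ be a free discrete cocompact subgroup. Take it small enough to act freely on $\mathfrak X$, with $\Gamma\backslash\Omega$ of genus $g\ge2$. The Cartan–Leray spectral sequence for $\mathfrak X\to\Gamma\backslash\mathfrak X$ gives an exact sequence
$$0\to H^1(\Gamma,K^{\pi_0(X)})\to H^1(\Gamma\backslash X,\mathcal O)\to (K\otimes_F\mathcal H_n)^\Gamma\to0.\tag{3.4}$$
The covering $\Gamma\backslash X\to\Gamma\backslash\Omega_K$ is étale. By Riemann–Roch, every irreducible representation $\rho$ of its group occurs in the middle term with multiplicity at least $(g-1)\dim\rho$. The group $\check G^1$ acts trivially on the first term. So $\rho$ occurs in the last term if $\dim\rho>1$.

(iii) By cor. 2.5, only the last assertion remains. For $n\geq1$ the group $\mathrm{Gal}(X_n/\Omega)$ is not abelian, so $H^1(\mathfrak X,\mathcal O)\neq0$ by (ii). Thus some $Y_v$ has positive genus. Its $G$-orbit is infinite, so $H^1(\mathfrak X,\mathcal O)$ has infinite rank. The quotient of $\mathrm{Pic}(X)$ by its torsion is then a torsion-free, countably based, compact $\mathbf Z_p$-module of infinite rank. Such a module is isomorphic to $\mathbf Z_p^{\mathbf N}$. ∎

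## 4. Multiplicities for $\mathrm{GL}_2(\mathbf Q_p)$

In this chapter $F=\mathbf Q_p$ and $p\ge5$, and we prove th. 0.1. We may enlarge $L$ whenever necessary.

For a supercuspidal type $M$ of level $\le n$, write $E[M]=\mathrm{Hom}_{\check G}(\mathrm{JL}(M),L\otimes E)$, and put
$$\mathcal A=\Omega^1(X_n)^b[M],\qquad \mathcal B=(\mathrm{LL}(M)^*)^b,\qquad \mathcal H=\mathcal H_n[M].$$

### 4.1. Recollections

We use the following results.

(a) There is an isomorphism $H^1_{\rm dR}(X_n)[M]\simeq M_{\rm dR}\otimes_L\mathrm{LL}(M)^*$ ([DL], [CDN1]). The space $\mathcal B$ is the dual of the completion of $\mathrm{LL}(M)$ with respect to a lattice $\mathrm{LL}(M)^+$ of finite type over $\mathcal O_L[G]$ [CDN2, lemma 5.3]. So cor. 3.3 gives an exact sequence
$$0\to\mathcal A\to M_{\rm dR}\otimes_L\mathcal B\to\mathcal H\to0.\tag{4.1}$$
It comes from an exact sequence of compact torsion-free $\mathcal O_L[G]$-modules. We may take for its middle term two copies of the dual of $\mathrm{LL}(M)^+$, since any two compact lattices are commensurable.

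(b) The space $\mathrm{Hom}_G(\Pi_{M,\mathcal L}^*,\mathcal B)$ has dimension $1$, because the space of smooth vectors of $\Pi_{M,\mathcal L}$ is $\mathrm{LL}(M)$ ([Cz], [Em]). The space $\mathrm{Hom}_G(\Pi_{M,\mathcal L}^*,\mathcal A)$ is identified by (4.1) with the line $\mathcal L\subset M_{\rm dR}$ ([DL], [CDN2, prop. 5.7]).

(c) Let $\delta$ be the central character of $\mathrm{LL}(M)$, and let $\mathfrak b$ be a block of absolutely irreducible mod $p$ representations with central character $\delta$. Let $J$ be the sum of the injective envelopes of its members in the category of locally finite $\mathcal O_L[G]$-modules with central character $\delta$. Put $P=J^\vee$, and let $(Z,\mathfrak m)$ be the centre of $\mathrm{End}_G(P)$. By Paškūnas [Pa] and Paškūnas–Tung [PT]:

- $J$ is also injective among all smooth representations with central character $\delta$ [Pa, prop. 5.16];
- $Z$ is the pseudo-deformation ring attached to $\mathfrak b$, so it is noetherian, and $J[\mathfrak m]$ has finite length;
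- if a maximal ideal $x$ of $Z[1/p]$ corresponds to an absolutely irreducible Galois representation, with associated Banach representation $\Pi_x$, then $P[1/p]/x\simeq(\Pi_x^*)^{\mu}$, where $\mu$ is the length of the reduction of $\Pi_x$.

The integer $\mu$ depends only on $\mathfrak b$, by the compatibility of the $p$-adic and mod $p$ correspondences ([Be], [Pa]).

(d) The ring $Z[1/p]$ acts on $\mathrm{Hom}_G(P,\mathcal B)$ through Kisin's quotient $R$. This quotient is reduced and Jacobson, and its closed points correspond to the $V_{M,\mathcal L}$ whose reduction is attached to $\mathfrak b$ ([CDN3]; see [CDN2, § 5.2 and the proof of th. 5.24]).

### 4.2. Multiplicities in families

**Proposition 4.2.** *Let $\Pi$ be an absolutely irreducible admissible unitary Banach representation of $G$. Then $\mathrm{Hom}_G(\Pi^*,\mathcal H)\simeq M_{\rm dR}/\mathcal L$ if $\Pi=\Pi_{M,\mathcal L}$, and this space is zero if $\Pi$ is not of this form.*

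*Proof.* We may assume that $\Pi$ has central character $\delta$. Let $\mathfrak b$ be the block of its reduction. If $\mathcal C$ is one of the terms of (4.1) and $\mathcal C^+$ is its compact lattice, put
$$\mathbf m(\mathcal C)=\mathrm{Hom}_G(P,\mathcal C^+),\qquad N(\mathcal C)=L\otimes_{\mathcal O_L}\big(\mathbf m(\mathcal C)\otimes_{\mathcal O_L} L/\mathcal O_L\big)^\vee .$$
By the injectivity of $J$, the functor $\mathrm{Hom}_G(P,-)$ is exact on these compact modules. Its values on the $\mathcal C^+$ are torsion-free. We get an exact sequence of $Z[1/p]$-modules
$$0\to N(\mathcal H)\to N(M_{\rm dR}\otimes\mathcal B)\to N(\mathcal A)\to0.\tag{4.3}$$

• *Finiteness.* We have $\mathbf m(\mathcal B)\otimes L/\mathcal O_L=\mathrm{Hom}_G(\mathrm{LL}(M)^+,J)$. As $\mathrm{LL}(M)^+$ is of finite type, each element of this module is killed by a power of $\mathfrak m$. Its $\mathfrak m$-torsion is finite because $J[\mathfrak m]$ is admissible. By Nakayama's lemma its dual is of finite type over $Z$. In view of (d), the three terms of (4.3) are therefore $R$-modules of finite type.

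• *Fibres.* Let $x$ be a closed point of $\mathrm{Spec}\,R$. By (c), the dual of $N(\mathcal C)/x$ is
$$\mathrm{Hom}_G(P[1/p]/x,\,\mathcal C)=\mathrm{Hom}_G(\Pi_x^*,\mathcal C)^{\mu}.\tag{4.4}$$
By (b), applied over the residue field of $x$, the fibre of $N(\mathcal A)$ at $x$ has dimension $\mu$. This dimension does not depend on $x$, and $R$ is reduced and Jacobson. So $N(\mathcal A)$ is a projective $R$-module.

• *Conclusion.* The sequence (4.3) thus splits over $R$, and stays exact modulo every $x$. By (4.4), the functor $\mathrm{Hom}_G(\Pi_x^*,-)$ preserves the exactness of (4.1). Together with (b), this proves the proposition when $\Pi=\Pi_{M,\mathcal L}$.

Finally, suppose that $\mathrm{Hom}_G(\Pi^*,\mathcal H)\ne0$. The space $\Pi^*$ is a quotient of $P[1/p]/x$ for some maximal ideal $x$ of $Z[1/p]$. Then $N(\mathcal H)/x\ne0$, so $x$ is a point of $\mathrm{Spec}\,R$. By (c) we have $\Pi=\Pi_x$, which is of the form $\Pi_{M,\mathcal L}$ by (d). ∎

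### 4.3. Proof of theorem 0.1

By th. 0.2 (i) and (ii),
$$L\otimes_{\mathbf Q_p}\mathrm{Pic}(X_{n,K})_{\mathbf Q}\simeq\bigoplus_M\ K\otimes_{\mathbf Q_p}\mathcal H_n[M]\otimes_L\mathrm{JL}(M),$$
where $M$ runs over the supercuspidal types of level $\le n$. The representation $\Pi_{M,\mathcal L}$ determines $M$ and $\mathcal L$. By prop. 4.2, the multiplicity space of $\Pi^*$ is zero unless $\Pi=\Pi_{M,\mathcal L}$, and in that case it equals
$$K\otimes_{\mathbf Q_p}(M_{\rm dR}/\mathcal L)\otimes_L\mathrm{JL}(M).$$

The space $K\otimes_{\mathbf Q_p}(M_{\rm dR}/\mathcal L)$ is the tangent space of $V_{M,\mathcal L}$ over $K$. The slopes of Frobenius on $D_{\rm pst}(V_{M,\mathcal L})$ are not integers, so $1-\varphi$ is bijective on $D_{\rm cris}(V_{M,\mathcal L}|_{\mathcal G_K})$. The Bloch–Kato exponential [BK, cor. 3.8.4] is therefore an isomorphism of this tangent space onto $H^1_f(K,V_{M,\mathcal L})$. This proves the theorem. ∎
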